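\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Interpolation spaces for $(H^1,L^\infty)$]{On the interpolation spaces for the couple $(H^1,L^\infty)$ in several variables and several parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all interpolation spaces between the real Hardy space $H^1(\R^n)$ and $L^\infty$. Each of them consists of the functions whose nontangential maximal function belongs to a fixed interpolation space for $(L^1,L^\infty)$. In particular $(H^1,L^\infty)$ is a Calder\'on couple, as Sharpley showed for $n=1$. We prove the same for product Hardy spaces with any number of factors, and we find the $K$-functional in that case. The result also holds for martingales with respect to an arbitrary filtration. The Calder\'on property fails for $(H^p,L^\infty)$ when $p<1$.
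\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The model for every complete description of the interpolation spaces of a couple is the theorem of Calder\'on \cite{cal} and Mityagin \cite{mit}. We will use it in Calder\'on's form. As usual, $f^*$ is the nonincreasing rearrangement of $|f|$.

\begin{theorem}\label{cm}
Let $f$ and $g$ belong to the spaces $L^1+L^\infty$ of two $\sigma$-finite measure spaces, and suppose that
\[
\int_0^t g^*(s)\,ds\le \int_0^t f^*(s)\,ds\quad\text{for all }t>0 .
\]
Then $g=Tf$ for some linear operator $T$ which has norm at most $1$ both from $L^1$ to $L^1$ and from $L^\infty$ to $L^\infty$.
\end{theorem}

The integral $\int_0^t f^*$ is the $K$-functional of $f$ for the couple $(L^1,L^\infty)$. A couple in which every inequality $K(\cdot,g)\le K(\cdot,f)$ is explained by a bounded operator taking $f$ to $g$ is called a \textit{Calder\'on couple}. If the norm of the operator can be bounded independently of $f$ and $g$, the couple is a \textit{uniform} Calder\'on couple.

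We want to know what becomes of Theorem \ref{cm} when $L^1$ is replaced by a Hardy space. Fix a splitting $\R^n=\R^{n_1}\times\dots\times\R^{n_d}$. For $x\in\R^n$ and $y\in(0,\infty)^d$ let $R(x,y)$ be the product of the open balls $B(x_i,y_i)\subset\R^{n_i}$, and let $P_y$ be the tensor product of the Poisson kernels of the $d$ factors at heights $y_1,\dots,y_d$. For $f\in L^1+L^\infty$ put
\[
Nf(z)=\sup\{|P_y*f(x)|: z\in R(x,y)\}.
\]
The space $H^1$ consists of those $f$ for which $\|f\|_{H^1}=\|Nf\|_1$ is finite. For $d=1$ it is the usual real Hardy space $H^1(\R^n)$. For $d\ge2$ it is the product Hardy space studied by Gundy and Stein \cite{gs} and by Chang and Fefferman \cite{cf1}. All functions in this paper are real valued.

Particular interpolation spaces for $(H^1,L^\infty)$ have long been known. For $d=1$ the real method was treated by Rivi\`ere and Sagher \cite{rs} and by Fefferman, Rivi\`ere and Sagher \cite{frs}, who expressed the $K$-functional through a maximal function. For the complex method see Janson and Jones \cite{jj} and Wolff \cite{wolff}. For $d=2$, Chang and Fefferman \cite{cf2} found a Calder\'on--Zygmund decomposition whose good part lies in $L^2$, and Lin \cite{lin} proved interpolation theorems for the scale of product Hardy spaces.

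The problem of finding \textit{all} interpolation spaces has been solved in one variable. Jones \cite{jones} proved that the analytic Hardy spaces $H^1$ and $H^\infty$ form a Calder\'on couple; see also Xu \cite{xu}. Sharpley \cite{sharpley} proved that the interpolation spaces for $(H^1(\R),L^\infty(\R))$ are obtained by requiring $Nf$ to lie in a rearrangement invariant space. As far as we know, the corresponding problem has remained open for $n\ge2$, and for $d\ge2$ even the $K$-functional has not been determined.

Here we solve the problem for all $n$ and $d$. We show that
\begin{equation}\label{kintro}
K(t,f;H^1,L^\infty)\approx\int_0^t (Nf)^*(s)\,ds ,
\end{equation}
that $(H^1,L^\infty)$ is a uniform Calder\'on couple, and that its interpolation spaces are precisely the spaces
\begin{equation}\label{hx}
H(X)=\{f\in L^1+L^\infty: Nf\in X\},\qquad \|f\|_{H(X)}=\|Nf\|_X,
\end{equation}
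where $X$ is an interpolation space for $(L^1,L^\infty)$.

There are two difficulties, both at the $L^\infty$ end. To map $Nf$ to $f$ by a linear operator, one wants to write $f=\sum_j 2^jb_j$ with control of each $\|b_j\|_{H^1}$ and with $\sum_j|b_j|$ bounded. In the standard atomic decomposition the different levels lie on top of each other, so this sum is not under control. Moreover, when $d\ge2$, removing the atoms above a given level need not leave a bounded function. One short correction argument, which uses no complex analysis, turns out to deal with both points.

That argument is given in Section \ref{general}, where we combine it with the $K$-divisibility theorem to construct operators from $(L^1,L^\infty)$ into a rather general couple $(H,L^\infty)$. In Section \ref{kfun} we check that $H^1$ is one of the spaces $H$ allowed there, and we prove \eqref{kintro}. Section \ref{spaces} contains the description of the interpolation spaces, followed by some consequences and by a version for martingales. The Appendix shows that the Calder\'on property is lost as soon as $H^1$ is replaced by $H^p$ with $p<1$.

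\section{Definitions and a general result about couples $(H,L^\infty)$}\label{general}

Our terminology is that of \cite{bs} and \cite{bk}. For a Banach couple $\vec A=(A_0,A_1)$ we write
\[
K(t,a;\vec A)=\inf\{\|a_0\|_{A_0}+t\|a_1\|_{A_1}:a=a_0+a_1\}.
\]
The norm of a linear operator $T:\vec A\to\vec B$ is the larger of its norms from $A_0$ to $B_0$ and from $A_1$ to $B_1$. Every interpolation space can be renormed so that it becomes exact. We abbreviate $(L^1,L^\infty)$ to $\vec L$, whatever the underlying $\sigma$-finite measure space may be.

We need the $K$-divisibility theorem of Brudnyi and Krugljak \cite[Theorem 3.2.7]{bk}. For earlier applications of it to Calder\'on couples see \cite{cw} and \cite{bs2}.

\begin{theorem}\label{kdiv}
There is an absolute constant $\gamma$ with the following property. Let $\{\phi_j\}$ be a finite or countable family of positive concave functions on $(0,\infty)$ with $\sum_j\phi_j(1)<\infty$, and let $K(t,a;\vec A)\le\sum_j\phi_j(t)$ for all $t>0$. Then $a=\sum_ja_j$ in $A_0+A_1$, where $K(t,a_j;\vec A)\le\gamma\phi_j(t)$ for all $j$ and $t$.
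\end{theorem}

The next definition isolates what we need to know about a Hardy space.

\begin{definition}\label{adm}
A Banach space $H$ of measurable functions on a $\sigma$-finite measure space $(\Sigma,\mu)$ is \textbf{admissible} with constant $\kappa$ if the following hold.

(a) $\|h\|_1\le\|h\|_H$ for all $h\in H$, and the closed unit ball of $H$ is closed in $L^1+L^\infty$.

(b) If $v\in L^2$ vanishes outside a set of measure at most $m<\infty$, then there is $h\in H$ with
\[
\|h\|_H\le\kappa\, m^{1/2}\|v\|_2\quad\text{and}\quad\|v-h\|_2\le\tfrac12\|v\|_2 .
\]
\end{definition}

Condition (b) does not mention $L^\infty$. Nevertheless it allows us to correct a whole sequence of functions so that the sum of their absolute values becomes bounded. The iteration used for this is of the same kind as the one in Wolff's reiteration theorem \cite{wolff}.

\begin{lemma}\label{correct}
Let $H$ be admissible with constant $\kappa$. Let $j$ run over an interval of $\Z$, and let $m_j\in[0,\infty)$ satisfy $m_{j+1}\le2^{-1/2}m_j$. If $\|v_j\|_2\le m_j^{1/2}$ for each $j$, then $v_j=h_j+u_j$, where
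\[
\|h_j\|_H\le14\kappa\, m_j\quad\text{and}\quad\sum_j|u_j|\le2\ \text{ a.e.}
\]
\end{lemma}

\begin{proof}
Let $E_j$ be the set where $\sum_{l\ge j}|v_l|>1$. Since $\sum_{l\ge j}m_l^{1/2}\le7m_j^{1/2}$, Chebyshev's inequality gives $\mu(E_j)\le49m_j$. Put $u_j'=v_j\chi_{\Sigma\setminus E_j}$. For a given point, the indices $j$ such that the point is not in $E_j$ form a final segment, and the sum of the $|v_l|$ from any such index onwards is at most $1$. Hence $\sum_j|u_j'|\le1$.

Applying (b) to $v_j\chi_{E_j}$, we obtain
\[
v_j=h_j'+u_j'+\tfrac12v_j',\qquad\|h_j'\|_H\le7\kappa\, m_j,\qquad\|v_j'\|_2\le m_j^{1/2}.
\]
The sequence $\{v_j'\}$ satisfies the same hypothesis as $\{v_j\}$, so we can repeat the construction indefinitely. The two resulting geometric series converge in $H$ and in $L^\infty$ respectively, and the remainders tend to $0$ in $L^2$.
\end{proof}

The case of a single index gives
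\begin{equation}\label{single}
K(t,v;H,L^\infty)\le(14\kappa+2)\,t^{1/2}\|v\|_2\qquad(v\in L^2,\ t>0).
\end{equation}
The full strength of the lemma is used in the following theorem. Decompositions with a bound like \eqref{sumG} below are also the basis of the results for analytic functions in \cite{jones} and \cite{xu}.

\begin{theorem}\label{up}
Let $H$ be admissible with constant $\kappa$. Let $g\in H+L^\infty$, and let $F\in L^1+L^\infty$ be a function on some $\sigma$-finite measure space such that
\[
K(t,g;H,L^\infty)\le\int_0^tF^*(s)\,ds\quad\text{for all }t>0.
\]
Then $g=TF$ for an operator $T:\vec L\to(H,L^\infty)$ whose norm is bounded by a constant depending only on $\kappa$.
\end{theorem}

\begin{proof}
In this proof $C$ denotes constants depending only on $\kappa$. We may assume that $F\ne0$.

\textit{Step 1: a more regular majorant.} For $j\in\Z$ let $d_j$ be the measure of the set where $|F|>2^j$, and put
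\[
m_j=\sum_{l\ge j}2^{(l-j)/2}d_l,\qquad w=\sum_{j\in\Z}2^j\chi_{(0,m_j)} .
\]
Then $m_{j+1}\le2^{-1/2}m_j$. Since $F\in L^1+L^\infty$, the number $m_j$ is finite whenever $d_j$ is finite, and this is so for all large $j$. The layer cake formula gives
\[
\int_0^tF^*\le\sum_j2^j\min(t,d_j)\le2\int_0^tF^* .
\]
Also $\min(t,d_j)\le\min(t,m_j)\le\sum_{l\ge j}2^{(l-j)/2}\min(t,d_l)$. Therefore
\begin{equation}\label{wF}
\int_0^tF^*\le\sum_j2^j\min(t,m_j)=\int_0^tw\le8\int_0^tF^* .
\end{equation}
By Theorem \ref{cm} it suffices to find an operator, defined on the couple $\vec L$ of $(0,\infty)$, which maps $w$ to $g$.

\textit{Step 2: division.} We apply Theorem \ref{kdiv} with $\phi_j(t)=2^j\min(t,m_j)$, setting $g_j=0$ if $m_j=0$. This gives $g=\sum_jg_j$ with $K(t,g_j;H,L^\infty)\le\gamma\phi_j(t)$. Letting $t\to0$ and $t\to\infty$ and using (a), we see that $\|g_j\|_\infty\le\gamma2^j$, and that $\|g_j\|_H\le\gamma2^jm_j$ if $m_j<\infty$.

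If some $m_j$ is infinite, let $j_0$ be the largest such index. In that case we replace $g_{j_0}$ by $\sum_{j\le j_0}g_j$, and we replace $g_j$ by $0$ for $j<j_0$. Otherwise let $j_0=-\infty$. In both cases the partial sums $p_j=\sum_{i\le j}g_i$ satisfy $|p_j|\le2\gamma\,2^j$.

\textit{Step 3: separating the levels.} Let $E_j$ be the set where $\sum_{l>j}2^{-l}|g_l|>1$. These sets decrease as $j$ increases, and for $j\ge j_0$
\[
\mu(E_j)\le\gamma\sum_{l>j}m_l\le4\gamma\, m_{j+1}<\infty .
\]
So $\|2^{-j}p_j\chi_{E_j}\|_2\le Cm_{j+1}^{1/2}$ for $j\geq j_0$, and Lemma \ref{correct} yields
\[
2^{-j}p_j\chi_{E_j}=h_j+u_j,\qquad\|h_j\|_H\le Cm_{j+1},\qquad\sum_j|u_j|\le C .
\]
For $j<j_0$ we have $p_j=0$, and we take $h_j=u_j=0$. Now define
\[
G_j=g_j-2^jh_j+2^{j-1}h_{j-1}.
\]
Then $G_j=0$ if $j<j_0$ or $m_j=0$, and
\begin{equation}\label{normG}
\|G_j\|_H\le C2^jm_j\quad\text{if }m_j<\infty .
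\end{equation}
We have $\|2^jh_j\|_1\le C2^jm_{j+1}\to0$ as $j\to+\infty$, and $\|2^jh_j\|_\infty\le C2^j\to0$ as $j\to-\infty$. Hence $\sum_jG_j=g$ in $L^1+L^\infty$.

The function $g_j-p_j\chi_{E_j}+p_{j-1}\chi_{E_{j-1}}$ vanishes on $E_j$, equals $p_j$ on $E_{j-1}\setminus E_j$, and equals $g_j$ outside $E_{j-1}$. Thus
\[
2^{-j}G_j=2^{-j}p_j\chi_{E_{j-1}\setminus E_j}+2^{-j}g_j\chi_{\Sigma\setminus E_{j-1}}+u_j-\tfrac12u_{j-1}.
\]
As $j$ varies, the first terms on the right are uniformly bounded and have disjoint supports. The absolute values of the second terms have sum at most $1$, for the same reason as in Lemma \ref{correct}. We conclude that
\begin{equation}\label{sumG}
\sum_j2^{-j}|G_j|\le C\quad\text{a.e.}
\end{equation}

\textit{Step 4: the operator.} For $x\in L^1+L^\infty$ on $(0,\infty)$ and $0<m_j<\infty$ let
\[
\ell_j(x)=\frac1{m_j}\int_0^{m_j}\frac{x(s)}{w(s)}\,ds .
\]
If $j_0$ is finite, let $\ell_{j_0}(x)$ be the limit of $k^{-1}\int_0^kx/w$ along a fixed free ultrafilter on the positive integers. This last functional vanishes on $L^1$. All these functionals satisfy $\ell_j(w)=1$ and $|\ell_j(x)|\le2^{-j}\|x\|_\infty$. Put
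\[
Tx=\sum_j\ell_j(x)G_j ,
\]
where the sum is over those $j\ge j_0$ for which $m_j>0$. If $x\in L^\infty$, then by \eqref{sumG} the series converges absolutely a.e.\ and $\|Tx\|_\infty\le C\|x\|_\infty$. If $x\in L^1$, then by \eqref{normG}
\[
\sum_{0<m_j<\infty}|\ell_j(x)|\,\|G_j\|_H\le C\int_0^\infty|x|\sum_j\frac{2^j\chi_{(0,m_j)}}{w}\,ds\le C\|x\|_1 ,
\]
with the convention $0/0=0$. So in this case the series converges absolutely in $H$, and hence also a.e. Thus $T:\vec L\to(H,L^\infty)$ has norm at most $C$, and $Tw=\sum_jG_j=g$.
\end{proof}

\section{The $K$-functional for the couple $(H^1,L^\infty)$}\label{kfun}

\subsection{The formula, and some notation.}
We return to $\R^n=\R^{n_1}\times\dots\times\R^{n_d}$. From now on $C$ denotes constants depending only on $n_1,\dots,n_d$. This section is devoted to the following result.

\begin{theorem}\label{kthm}
The space $H^1$ is admissible. A function $f\in L^1+L^\infty$ belongs to $H^1+L^\infty$ if and only if $Nf\in L^1+L^\infty$, and then
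\begin{equation}\label{kform}
\int_0^t(Nf)^*(s)\,ds\le K(t,f;H^1,L^\infty)\le C\int_0^t(Nf)^*(s)\,ds\quad\text{for all }t>0 .
\end{equation}
\end{theorem}

Part of this is immediate. The operator $N$ is sublinear and $\|Nu\|_\infty\le\|u\|_\infty$, which gives the first inequality in \eqref{kform}. Since $P_{(\varepsilon,\dots,\varepsilon)}*f\to f$ locally in $L^1$, we have $|f|\le Nf$ a.e. Finally,
\begin{equation}\label{fatou}
Nf\le\liminf_kNf_k\quad\text{if }P_y*f_k(x)\to P_y*f(x)\text{ for all }(x,y).
\end{equation}
This applies in particular when $f_k\to f$ in $L^1+L^\infty$. By Fatou's lemma, $H^1$ is therefore complete and satisfies condition (a) of Definition \ref{adm}.

Let $M$ be the strong maximal operator, defined by averages over all sets $R(x,y)$ containing the given point. It is bounded on $L^2$, so that
\begin{equation}\label{enlarge}
|\{M\chi_E>\delta\}|\le C\delta^{-2}|E| .
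\end{equation}
We write $dy/y$ for $\prod_idy_i/y_i$, and $d\sigma=dx\,dy/y$. The norm of $L^2(\sigma)$ is denoted by $\|\cdot\|_\sigma$. The tent over an open set $U$ is $\widehat U=\{(x,y):R(x,y)\subset U\}$. If $\theta=\theta^1\otimes\dots\otimes\theta^d$, then $\theta_y$ is the tensor product of the dilates $\theta^i_{y_i}=y_i^{-n_i}\theta^i(\cdot/y_i)$.

On each factor we fix two smooth radial functions $\varphi^i$ and $\psi^i$ supported in the open unit ball. The first is nonnegative and has integral $1$. The second has vanishing moments of order at most $n$, and its Fourier transform $\mathcal F\psi^i$ is nonnegative and satisfies $\int_0^\infty\mathcal F\psi^i(s\xi)^2\,ds/s=1$ for $\xi\ne0$. Let $\varphi$ and $\psi$ be the corresponding tensor products, and set
\[
\Lambda f(x,y)=\psi_y*f(x),\qquad Df(x,y)=c_0\,y_1\cdots y_d\,\partial_{y_1}\cdots\partial_{y_d}(P_y*f)(x).
\]
By Plancherel's theorem $\Lambda$ and $D$ are bounded from $L^2$ to $L^2(\sigma)$, and for a suitable constant $c_0$
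\begin{equation}\label{repro}
\Lambda^*\Lambda=\Lambda^*D=I\ \text{ on }L^2,\qquad\text{where }\ \Lambda^*A=\int\psi_y*A(\cdot,y)\,\frac{dy}y .
\end{equation}

We will quote one more fact. The area function
\[
\mathcal Sv(z)=\Bigl(\int\frac{\chi_{R(x,y)}(z)}{|R(x,y)|}\,|\Lambda v(x,y)|^2\,d\sigma\Bigr)^{1/2}
\]
satisfies
\begin{equation}\label{area}
\|\mathcal Sv\|_{3/2}\le C\|v\|_{3/2}.
\end{equation}
For $d=1$ see \cite[Chapter I, \S6.3]{stein}. The general case follows by applying the Hilbert space valued extension of that inequality in each factor in turn.

\subsection{Three lemmas.}
The lemmas of this subsection are variants of known results. We prove them in the form we need, for any number of factors. The first one, and its proof, are essentially due to Merryfield \cite{merry}.

For a measurable set $\Omega$ let
\[
\Gamma(\Omega)=\{(x,y):\varphi_y*\chi_\Omega(x)>1/2\}.
\]
If $(x,y)\in\Gamma(\Omega)$, then $\Omega$ occupies at least a fixed proportion of $R(x,y)$. Hence, by \eqref{enlarge},
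\begin{equation}\label{gamma}
\Gamma(\Omega)\subset\widehat U\quad\text{for an open set $U$ with }|U|\le C|\Omega| .
\end{equation}

\begin{lemma}\label{mer}
Let $f\in L^\infty$, $\lambda>0$ and $\Omega=\{Nf>\lambda\}$. Then, for every open set $U$ of finite measure,
\[
\int_{\widehat U\setminus\Gamma(\Omega)}|Df|^2\,d\sigma\le C\lambda^2|U| .
\]
\end{lemma}

\begin{proof}
We first work in a single factor, and omit its index. Let $u(x,y)$ be bounded and harmonic for $y>-\varepsilon$, so that $|\nabla u|=O(1/(y+\varepsilon))$. Here $\nabla$ is the gradient in $(x,y)$. Let $g\in L^2$, $v=\varphi_y*g$ and $w=(x\varphi)_y*g$. Then $\partial_yv=-\operatorname{div}_xw$. Since $\Delta(u^2)=2|\nabla u|^2$, we have
\begin{align*}
2y|\nabla u|^2v^2={}&\operatorname{div}\bigl(yv^2\nabla(u^2)\bigr)-\partial_y(u^2v^2)-2\operatorname{div}_x(u^2vw)\\
&-4yuv\,\nabla u\cdot\nabla v+4uv\,w\cdot\nabla_xu+2u^2\,w\cdot\nabla_xv .
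\end{align*}
The second line is at most $y|\nabla u|^2v^2+9u^2(y^2|\nabla v|^2+|w|^2)/y$. We integrate over $a<y<b$, absorb the term $y|\nabla u|^2v^2$ into the left side, and let $a\to0$ and $b\to\infty$. The divergences in $x$ integrate to zero. The boundary terms from $yv^2\partial_y(u^2)$ are $O(a)$ and $O(\|v(\cdot,b)\|_2^2)$, and both tend to zero. We obtain
\begin{equation}\label{one}
\iint|y\,\partial_yu|^2\,|\varphi_y*g|^2\,dx\frac{dy}y\le\int u(x,0)^2g^2\,dx+9\iint u^2\,|\eta_y*g|^2\,dx\frac{dy}y ,
\end{equation}
where $\eta=(\nabla_x\varphi,\operatorname{div}_x(x\varphi),x\varphi)$. This vector function is smooth, is supported in the open unit ball, and has integral zero.

Now take $u(x,y)=P_{y+(\varepsilon,\dots,\varepsilon)}*f(x)$ and $g=\chi_{U\setminus\Omega}$. For $i=1,\dots,d$ in turn we apply \eqref{one} in the variables $(x_i,y_i)$, with all other variables frozen. At the $i$th step the harmonic function is $\partial_{y_{i+1}}\cdots\partial_{y_d}u$, and $g$ is replaced by its convolutions in the other factors. The result is
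\[
\int|y_1\cdots y_d\,\partial_{y_1}\cdots\partial_{y_d}u|^2\,|\varphi_y*g|^2\,d\sigma
\le9^d\sum_{J\subset\{1,\dots,d\}}\iint u(x,y^J)^2\,|\eta^J_{y_J}*g|^2\,dx\frac{dy_J}{y_J}.
\]
Here $y_J=(y_i)_{i\in J}$, the vector $y^J$ is $y_J$ completed by zeros, and $\eta^J_{y_J}*$ is convolution with $\bigotimes_{i\in J}\eta^i_{y_i}$ in the factors belonging to $J$.

If $\eta^J_{y_J}*g(x)\ne0$, there is a point $z\notin\Omega$ with $|z_i-x_i|<y_i$ for $i\in J$ and $z_i=x_i$ for $i\notin J$. Then $|u(x,y^J)|\le Nf(z)\le\lambda$. So, by Plancherel's theorem, the right side is at most $C\lambda^2\|g\|_2^2\le C\lambda^2|U|$. On $\widehat U\setminus\Gamma(\Omega)$ we have $\varphi_y*g\ge1/2$. It remains to let $\varepsilon\to0$ and use Fatou's lemma.
\end{proof}

The second lemma contains two standard properties of the atoms of Chang and Fefferman \cite{cf1}.

\begin{lemma}\label{atom}
Let $U$ be an open set of finite measure, let $A\in L^2(\sigma)$ vanish outside $\widehat U$, and let $a=\Lambda^*A$. Then:

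(i) $\|a\|_{H^1}\le C|U|^{1/2}\|A\|_\sigma$.

(ii) If $B\in L^2(\sigma)$ satisfies $\int_{\widehat V}|B|^2d\sigma\le\lambda^2|V|$ for all open sets $V$, then
\[
|\langle\Lambda^*B,a\rangle|\le C\lambda|U|^{1/2}\|A\|_\sigma .
\]
\end{lemma}

\begin{proof}
By approximation and \eqref{fatou} we may assume that $A$ vanishes for $y$ outside a compact subset of $(0,\infty)^d$. Call $\theta=\theta^1\otimes\dots\otimes\theta^d$ a bump if each $\theta^i$ is supported in the open unit ball and has $C^{n+1}$ norm at most $1$. By Taylor's formula and the moment conditions,
\begin{equation}\label{taylor}
|\theta^i_{s_i}*\psi^i_{y_i}|\le C(y_i/s_i)^{n+1}s_i^{-n_i}\chi_{B(0,2s_i)}\quad\text{if }y_i\le s_i .
\end{equation}

(i) A smooth dyadic partition of unity writes the Poisson kernel of a factor, at height $1$ and translated by a vector of length less than $1$, as $C\sum_{l\ge0}2^{-l}\theta^{(l)}_{2^{l+1}}$ with bumps $\theta^{(l)}$. Hence $Na\le C\sup|\theta_s*a|$, where the supremum is over all bumps $\theta$ and all $s\in(0,\infty)^d$.

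For $\rho\ge1$ let $U_\rho=\{M\chi_U>(1+\rho)^{-n}\}$, and let $z\notin U_\rho$. If $\theta_s*\psi_y*A(\cdot,y)(z)\ne0$, then $z\in R(x,s+y)$ for some $(x,y)\in\widehat U$. Thus $M\chi_U(z)\ge\prod_i(1+s_i/y_i)^{-n_i}$, which forces $y_i\le s_i/\rho$ for at least one $i$. By inclusion and exclusion, $\theta_s*a(z)$ is therefore a sum, with signs, over the nonempty sets $J\subset\{1,\dots,d\}$, of the integrals
\[
I_J=\int_{\{y:\ y_i\le s_i/\rho\text{ for }i\in J\}}\theta_s*\psi_y*A(\cdot,y)(z)\,\frac{dy}y .
\]
Let $a_{y_J}$ be the function obtained from $A$ by applying the operator $\Lambda^*$ only in the factors outside $J$. Then $\int\|a_{y_J}\|_2^2\,dy_J/y_J\le\|A\|_\sigma^2$. By \eqref{taylor} and the Cauchy--Schwarz inequality,
\begin{align*}
|I_J|&\le C\int_{\{y_i\le s_i/\rho,\ i\in J\}}\prod_{i\in J}(y_i/s_i)^{n+1}\,Ma_{y_J}(z)\,\frac{dy_J}{y_J}\\
&\le C\rho^{-n-1}\Bigl(\int Ma_{y_J}(z)^2\,\frac{dy_J}{y_J}\Bigr)^{1/2}.
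\end{align*}
It follows that the $L^2$ norm of $Na$ on the complement of $U_\rho$ is at most $C\rho^{-n-1}\|A\|_\sigma$. Also $\|Na\|_2\le C\|Ma\|_2\le C\|A\|_\sigma$, and $|U_\rho|^{1/2}\le C\rho^n|U|^{1/2}$ by \eqref{enlarge}. We get (i) by applying the Cauchy--Schwarz inequality on $U_1$ and on the sets $U_{2^{k+1}}\setminus U_{2^k}$, $k\ge0$. These sets cover $\R^n$ unless $U$ is empty.

(ii) With coordinatewise division, $\Lambda a=\int A^r\,dr/r$, where $r\in(0,\infty)^d$ and
\[
A^r(\cdot,s)=\psi_s*\psi_{s/r}*A(\cdot,s/r).
\]
By \eqref{taylor} we have $\|A^r\|_\sigma\le C\prod_i\min(r_i,1/r_i)^{n+1}\|A\|_\sigma$. If $A^r(z,s)\ne0$, then $R(z,s)\subset R(x,2s+y)$ for some $(x,y)\in\widehat U$ with $y=s/r$. So $M\chi_U\ge\prod_i(1+2r_i)^{-n_i}$ on $R(z,s)$. By \eqref{enlarge}, $A^r$ vanishes outside the tent over an open set $V_r$ with $|V_r|^{1/2}\le C\prod_i(1+2r_i)^{n_i}|U|^{1/2}$. Consequently
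\[
|\langle B,\Lambda a\rangle|\le\lambda\int|V_r|^{1/2}\|A^r\|_\sigma\,\frac{dr}r\le C\lambda|U|^{1/2}\|A\|_\sigma .\qedhere
\]
\end{proof}

The third lemma is a form of the Calder\'on--Zygmund decomposition of \cite{cf2}.

\begin{lemma}\label{cz}
Let $v\in L^2$ vanish outside a set of measure at most $m<\infty$. Then $v=\Lambda^*A+e$, where $\|e\|_2\le\frac12\|v\|_2$, $\|A\|_\sigma\le\|v\|_2$, and $A$ vanishes outside the tent over an open set $U$ with $|U|\le Cm$.
\end{lemma}

\begin{proof}
We may assume that $v\neq0$. By \eqref{area} and H\"older's inequality,
\[
\int(\mathcal Sv)^{3/2}\le Cm^{1/4}\|v\|_2^{3/2}.
\]
Let $\beta=\delta m^{-1/2}\|v\|_2$, $E=\{\mathcal Sv>\beta\}$ and $U=\{M\chi_E>1/2\}$. Then $|U|\le C|E|\le C\delta^{-3/2}m$. If $(x,y)\notin\widehat U$, then at least half of $R(x,y)$ lies outside $E$. Therefore
\[
\int_{(x,y)\notin\widehat U}|\Lambda v|^2\,d\sigma\le2\int_{\R^n\setminus E}(\mathcal Sv)^2\le2\beta^{1/2}\int(\mathcal Sv)^{3/2}\le C\delta^{1/2}\|v\|_2^2 .
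\]
Fix $\delta$ so that $C\delta^{1/2}=1/4$, take $A=\chi_{\widehat U}\Lambda v$, and use \eqref{repro}.
\end{proof}

\subsection{Proof of Theorem \ref{kthm}.}
Lemma \ref{cz} and Lemma \ref{atom}(i) give condition (b) of Definition \ref{adm}. So $H^1$ is admissible, and \eqref{single} is available.

Let $Nf\in L^1+L^\infty$ with $f\ne0$, fix $t>0$, and put $\lambda=t^{-1}\int_0^t(Nf)^*$. Then
\[
|\{Nf>\lambda\}|\le t\quad\text{and}\quad\int(Nf-\lambda)_+\le t\lambda .
\]
We must show that $f\in H^1+L^\infty$ and $K(t,f;H^1,L^\infty)\le Ct\lambda$. In the first three steps we assume that $f$ is bounded. No constant will depend on $\|f\|_\infty$.

\textit{Step 1: truncation.} Let $f_0=f\chi_{\{|f|>\lambda\}}$. This function vanishes outside a set of measure at most $t$, so it belongs to $L^2\cap L^\infty$. We have $|f-f_0|\le\lambda$, and hence $Nf_0\le Nf+\lambda$. The sets $\Omega_k=\{Nf_0>2^k\lambda\}$ are empty for large $k$, and they satisfy
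\begin{equation}\label{levels}
\sum_{k\ge2}2^k\lambda|\Omega_k|\le2\int_{\Omega_2}Nf_0\le4\int(Nf_0-2\lambda)_+\le4t\lambda .
\end{equation}

\textit{Step 2: removing the atoms.} For $k\ge2$ let $A_k$ be the restriction of $Df_0$ to $\Gamma(\Omega_k)\setminus\Gamma(\Omega_{k+1})$, and let $B$ be its restriction to the complement of $\Gamma(\Omega_2)$. By \eqref{gamma}, $A_k$ vanishes outside the tent over a set of measure at most $C|\Omega_k|$. Lemma \ref{mer} then gives $\|A_k\|_\sigma\le C2^k\lambda|\Omega_k|^{1/2}$. By Lemma \ref{atom}(i) and \eqref{levels}, the function $h=\sum_{k\ge2}\Lambda^*A_k$ satisfies
\[
\|h\|_{H^1}\le Ct\lambda .
\]
By \eqref{repro}, the remainder $b=f_0-h$ equals $\Lambda^*B$. A second application of Lemma \ref{mer} shows that $\int_{\widehat V}|B|^2d\sigma\le C\lambda^2|V|$ for all open sets $V$.

\textit{Step 3: the large values of the remainder.} Let $v=b\chi_{\{|b|>\lambda\}}$, so that $|b-v|\le\lambda$. Where $v\ne0$, either $f_0\ne0$ or $|h|>\lambda$. Thus $v\in L^2$ vanishes outside a set of measure at most $Ct$. Write $v=a+e$ with $a=\Lambda^*A$, as in Lemma \ref{cz}. By Lemma \ref{atom}(i),
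\[
\|e\|_1\le\|v\|_1+\|a\|_1\le Ct^{1/2}\|v\|_2 .
\]
Using Lemma \ref{atom}(ii) for the first term below, we obtain
\[
\|v\|_2^2=\langle b,v\rangle=\langle b,a\rangle+\langle b-v,e\rangle+\langle v,e\rangle\le C\lambda t^{1/2}\|v\|_2+\tfrac12\|v\|_2^2 .
\]
Hence $\|v\|_2\le C\lambda t^{1/2}$, and \eqref{single} gives $K(t,v;H^1,L^\infty)\le Ct\lambda$. Since
\[
f=h+v+(b-v)+(f-f_0)
\]
and the last two terms are bounded by $\lambda$, we have $K(t,f;H^1,L^\infty)\le Ct\lambda$.

\textit{Step 4: unbounded functions.} For general $f$, the functions $f_k=P_{(1/k,\dots,1/k)}*f$ are bounded and satisfy $Nf_k\le Nf$. So $f_k=h_k+u_k$ with $\|h_k\|_{H^1}\le Ct\lambda$ and $\|u_k\|_\infty\le C\lambda$. Along a subsequence, $u_k$ converges weak$^*$ to some $u$ with $\|u\|_\infty\le C\lambda$. The Poisson integrals of $h_k$ then converge pointwise to that of $f-u$. By \eqref{fatou} and Fatou's lemma, $\|f-u\|_{H^1}\le Ct\lambda$. \qed

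\section{The interpolation spaces for the couple $(H^1,L^\infty)$}\label{spaces}

\subsection{The main theorem.}
We can now prove the results announced in the introduction. Write $\vec H=(H^1,L^\infty)$, and recall the spaces $H(X)$ from \eqref{hx}.

\begin{theorem}\label{main}
For every splitting $\R^n=\R^{n_1}\times\dots\times\R^{n_d}$ the following hold.

(i) For each $f\in H^1+L^\infty$ there are operators $S:\vec H\to\vec L$ and $T:\vec L\to\vec H$ such that $Sf=Nf$, $T(Nf)=f$, $\|S\|\le1$ and $\|T\|\le C$.

(ii) $\vec H$ is a uniform Calder\'on couple.

(iii) A Banach space $Y$ is an interpolation space for $\vec H$ if and only if $Y=H(X)$, with equivalent norms, for some interpolation space $X$ for $\vec L$.
\end{theorem}

\begin{proof}
(i) The operator $T$ is provided by Theorems \ref{up} and \ref{kthm}. For $S$ we use a familiar linearization (cf.\ \cite{ac}). The map $N$ is sublinear from $H^1+L^\infty$ into the Dedekind complete lattice $L^1+L^\infty$. By the Hahn--Banach--Kantorovich theorem \cite[Theorem 1.25]{ab}, a linear map on a subspace which is dominated by such a map has a linear extension which is still dominated by it. We extend $\alpha f\mapsto\alpha Nf$ in this way. Since $N(-x)=Nx$, the extension $S$ satisfies
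\begin{equation}\label{dom}
|Sx|\le Nx\quad\text{for all }x\in H^1+L^\infty ,
\end{equation}
and so $\|S\|\le1$.

(ii) Suppose that $K(t,g;\vec H)\le K(t,f;\vec H)$ for all $t$. By \eqref{kform} we have $K(t,g;\vec H)\le C\int_0^t(Nf)^*$. Theorem \ref{up} gives an operator $\vec L\to\vec H$ of norm at most $C$ which maps $Nf$ to $g$. We compose it with $S$.

(iii) Let $X$ be an exact interpolation space for $\vec L$. By Theorem \ref{cm}, if $x\in X$ and $K(\cdot,x';\vec L)\le K(\cdot,x;\vec L)$, then $x'\in X$ and $\|x'\|_X\le\|x\|_X$. In particular $X$ is a lattice, and $H(X)$ is a normed space. It lies between $H^1\cap L^\infty$ and $H^1+L^\infty$, by Theorem \ref{kthm}. It is complete because, by \eqref{fatou}, $N(\sum f_k)\le\sum Nf_k$ for every series converging in $L^1+L^\infty$. If $W:\vec H\to\vec H$ is bounded, then \eqref{kform} gives
\[
K(t,N(Wf);\vec L)\le C\|W\|\,K(t,Nf;\vec L).
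\]
So $W$ is bounded on $H(X)$.

Conversely, let $Y$ be an exact interpolation space for $\vec H$. Following Aronszajn and Gagliardo \cite{ag}, let $X$ consist of all $x\in L^1+L^\infty$ for which
\[
\|x\|_X=\|x\|_{L^1+L^\infty}+\sup\{\|Wx\|_Y:\ W:\vec L\to\vec H,\ \|W\|\le1\}
\]
is finite, where $\|Wx\|_Y=\infty$ if $Wx\notin Y$. This is an exact interpolation space for $\vec L$. If $Nf\in X$, then $f=T(Nf)\in Y$ and $\|f\|_Y\le C\|Nf\|_X$. If $f\in Y$, then $\|W(Nf)\|_Y=\|WSf\|_Y\le\|f\|_Y$ for every $W$ as above. Hence $\|Nf\|_X\le\|f\|_{H^1+L^\infty}+\|f\|_Y$. Thus $Y=H(X)$.
\end{proof}

\subsection{Consequences, and a version for martingales.}
Theorem \ref{main} transfers every interpolation formula for the spaces $X$ to the spaces $H(X)$.

\begin{corollary}\label{functor}
Let $X_0$ and $X_1$ be interpolation spaces for $\vec L$. For every exact interpolation functor $\Phi$,
\[
\Phi(H(X_0),H(X_1))=H(\Phi(X_0,X_1))
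\]
with equivalent norms. If $(X_0,X_1)$ is a Calder\'on couple, then so is $(H(X_0),H(X_1))$.
\end{corollary}

\begin{proof}
Let $S_f$ and $T_f$ be the operators of Theorem \ref{main}(i). By \eqref{dom}, $S_f$ maps $H(X_i)$ to $X_i$. Since $K(t,N(T_fx);\vec L)\le CK(t,x;\vec L)$, the operator $T_f$ maps $X_i$ to $H(X_i)$. In both cases the bounds do not depend on $f$. The formula now follows from $S_ff=Nf$ and $T_f(Nf)=f$.

These operators also show that the $K$-functional of $f$ for $(H(X_0),H(X_1))$ is equivalent to that of $Nf$ for $(X_0,X_1)$. So, if $(X_0,X_1)$ is a Calder\'on couple and $K(\cdot,g)\le K(\cdot,f)$, then $Ng=W(Nf)$ for some bounded operator $W$ on $(X_0,X_1)$. The operator $T_gWS_f$ maps $f$ to $g$.
\end{proof}

For example, $H(L^p)=L^p$ for $1<p<\infty$, and $(L^1,L^p)$ is a Calder\'on couple by \cite{ls}. Hence $(H^1,L^p)$ is a Calder\'on couple as well.

Euclidean geometry played no role in Section \ref{general}, nor in the proofs just given. To illustrate this, consider a probability space whose $\sigma$-algebra is generated by a filtration with conditional expectations $\mathbb E_k$, $k\ge0$. No regularity of the filtration is assumed. Put $f_k=\mathbb E_kf$, $Nf=\sup_k|f_k|$ and $\|f\|_{H^1}=\|Nf\|_1$.

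\begin{theorem}\label{mart}
Theorems \ref{kthm} and \ref{main} and Corollary \ref{functor} hold for this martingale Hardy space, and the constant $C$ can be taken to be absolute.
\end{theorem}

\begin{proof}
Only condition (b) and the second inequality in \eqref{kform} require a new argument. We stop the martingale and compensate its last jump, in the manner of Gundy's decomposition \cite{gundy}.

Given $f\in L^1$ and $\lambda>0$, let $\tau$ be the first $k$ with $|f_k|>\lambda$, and let $\Omega=\{\tau<\infty\}$. Set $\xi_k=f_k\chi_{\{\tau=k\}}$, $a_0=0$, and $a_k=\mathbb E_{k-1}\xi_k$ for $k\ge1$. Then $\sum\|a_k\|_1\le\sum\|\xi_k\|_1\le\int_\Omega|f|$. We have $f=h+a+f\chi_{\{\tau=\infty\}}$, where
\[
h=(f-f_\tau)\chi_\Omega+\sum_k(\xi_k-a_k),\qquad a=\sum_ka_k .
\]
The maximal function of $(f-f_\tau)\chi_\Omega$ is at most $2\chi_\Omega Nf$, and that of $\xi_k-a_k$ is $|\xi_k-a_k|$. For $1\le k\le l$,
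\[
\mathbb E_{k-1}(a_k+\dots+a_l)=f_{k-1}\chi_{\{\tau\ge k\}}-\mathbb E_{k-1}(f_l\chi_{\{\tau>l\}}),
\]
and this is bounded by $2\lambda$. In particular $|a_k|\le2\lambda$. We now take expectations in
\[
(a_1+\dots+a_l)^2\le2\sum_{k=1}^la_k(a_k+\dots+a_l)
\]
and let $l\to\infty$. Altogether,
\begin{equation}\label{mdec}
\|h\|_{H^1}\le4\int_\Omega Nf,\qquad\|a\|_2^2\le4\lambda\int_\Omega|f|,\qquad|f\chi_{\{\tau=\infty\}}|\le\lambda .
\end{equation}

To prove (b), let $0\ne f\in L^2$ vanish outside a set of measure at most $m$, and take $\lambda=\|f\|_2/(100m^{1/2})$. Then $\|f\|_1\le m^{1/2}\|f\|_2$, and \eqref{mdec} gives $\|f-h\|_2\le(\frac15+\frac1{100})\|f\|_2$. By Doob's inequalities, $\Omega$ has measure at most $100m$ and $\|Nf\|_2\le2\|f\|_2$. So $\|h\|_{H^1}\le80m^{1/2}\|f\|_2$.

To prove \eqref{kform}, take $\lambda=t^{-1}\int_0^t(Nf)^*$. Then $\Omega$ has measure at most $t$, so $\int_\Omega Nf\le t\lambda$. By \eqref{mdec}, $\|h\|_{H^1}\le4t\lambda$ and $\|a\|_2\le2\lambda t^{1/2}$. It remains to apply \eqref{single} to $a$.
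\end{proof}

The proof of Theorem \ref{mart} uses a stopping time, and that of Theorem \ref{kthm} uses harmonic functions. Neither covers the natural common generalization of the two settings.

\begin{question}
Does Theorem \ref{main} hold for multiparameter martingales with respect to a product of arbitrary filtrations?
\end{question}

\section{Appendix: $(H^p,L^\infty)$ is not a Calder\'on couple when $0<p<1$}

Let $d=1$ and $0<p<1$, and let $H^p=H^p(\R^n)$ be the real Hardy space, with the quasi-norm given by the grand maximal function. Constants may now depend on $p$. We use three standard facts \cite[Chapter III]{stein}.

\begin{itemize}
\item A bounded function $b$ supported in a cube $Q$, with vanishing moments of order at most $n(1/p-1)$, satisfies $\|b\|_{H^p}\le C|Q|^{1/p}\|b\|_\infty$.
\item A locally bounded function $h\in H^p$ satisfies $\|h\|_p\le C\|h\|_{H^p}$.
\item If $\theta_Q$ is an $L^1$-normalized copy, on a cube $Q$, of a fixed smooth function supported in the unit cube, then $|\langle h,\theta_Q\rangle|\le C|Q|^{-1/p}\|h\|_{H^p}$.
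\end{itemize}

Fix a nonzero function $b$ on the unit cube with $|b|\le1$ and with these vanishing moments. Choose disjoint cubes $Q_k$, $k\ge1$, tending to infinity, with $|Q_k|^{1/p}=4^{-k}$. Let $g_k$ be $2^k$ times the copy of $b$ on $Q_k$. Divide $Q_k$ into $k^n$ equal cubes, and let $f_k$ be $2^k$ times the sum of the copies of $b$ on them. Both $f_k$ and $g_k$ are bounded by $2^k$ and have $H^p$ quasi-norm at most $C2^{-k}$. So $f=\sum f_k$ and $g=\sum g_k$ belong to $H^p$, and splitting the second series at a suitable index gives
\[
K(t,g;H^p,L^\infty)\le C\min(1,t^{1/2}).
\]
On the other hand, the functions $f_k$ and $g_k$ are equimeasurable. Hence there is $c>0$ such that, if $f=h+u$ and $\|u\|_\infty\le c2^k$, then $\|h\|_p\ge c2^{-k}$. This shows that $K(t,f;H^p,L^\infty)\ge c'\min(1,t^{1/2})$ for some $c'>0$.

If the couple were a Calder\'on couple, there would therefore be a bounded operator $T$ on it with $Tf=g$. Choose a smooth $\theta$ supported in the unit cube with $\int b\theta=1$, and let $\theta_k$ be $|Q_k|^{-1}$ times its copy on $Q_k$. Then $\langle g,\theta_k\rangle=2^k$. The functional $x\mapsto\langle Tx,\theta_k\rangle$ has norm at most $C\|T\|$ on $L^\infty$ and at most $C4^k\|T\|$ on $H^p$. Now $f_j$ is a sum of $j^n$ functions, each of $H^p$ quasi-norm at most $C2^{-j}j^{-n/p}$. Consequently
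\[
1=2^{-k}\sum_{j\ge1}\langle Tf_j,\theta_k\rangle\le C\|T\|\sum_{j\ge1}\min\bigl(2^{j-k},\,2^{k-j}j^{\,n-n/p}\bigr).
\]
Since $p<1$, the right side tends to $0$ as $k\to\infty$, by dominated convergence. So no such operator exists.

\end{document}
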